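\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\PCP}{\mathsf{PCP}}
\newcommand{\oPCP}{\omega\mathsf{PCP}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\tta}{\mathtt{a}}
\newcommand{\ttb}{\mathtt{b}}
\newcommand{\ttc}{\mathtt{c}}
\newcommand{\ttx}{\mathtt{x}}
\newcommand{\tty}{\mathtt{y}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\code}[1]{\langle #1\rangle}
\newcommand{\qacc}{q_{\mathrm{acc}}}
\newcommand{\qrej}{q_{\mathrm{rej}}}
\newcommand{\egdef}{\stackrel{\text{\tiny def}}{=}}

\begin{document}

\title{Undecidability of Post's Correspondence Problem for Three Pairs}
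\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Post's Correspondence Problem is shown undecidable for three pairs of
words. Since it is decidable for two pairs, this settles the last open case.
The same threshold is obtained for infinite solutions. As a consequence,
mortality is undecidable for four $3\times3$ integer matrices.
\end{abstract}

\section{Introduction}
\label{sec-intro}

\emph{Post's Correspondence Problem} ($\PCP$) asks, for two morphisms
$u,v:\Sigma^*\to\Gamma^*$, whether $u(\sigma)=v(\sigma)$ holds for some
non-empty word $\sigma$. Such a word is a \emph{solution}, and the
$(u(t),v(t))$ with $t\in\Sigma$ are the \emph{pairs} of the instance. We
write $\PCP(k)$ for the restriction to $k$ pairs, and $\oPCP(k)$ for the
variant that asks for an infinite solution $\sigma\in\Sigma^\omega$.

Post proved $\PCP$ undecidable in 1946~\cite{post}. Ehrenfeucht,
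Karhum\"aki and Rozenberg showed in 1982 that $\PCP(2)$ is
decidable~\cite{EKR}. The number of pairs known to suffice for
undecidability went down to ten~\cite{claus}, nine~\cite{pansiot},
seven~\cite{MS}, five~\cite{neary,halava}, and very recently, in work of
Halava and Salo, four~\cite{HS}. This left $\PCP(3)$ open. For infinite
solutions the gap was wider: $\oPCP(2)$ is decidable~\cite{HHK}, while the
best published undecidability result known to us is for
$\oPCP(8)$~\cite{DL}.

In this article we show that \emph{$\PCP(3)$ and $\oPCP(3)$ are both
undecidable} (Theorem~\ref{theo-main}). This holds already for instances of
the form
\begin{equation}
\label{eq-shape}
(10^M,\ 0)\,,\qquad (10^N,\ 00)\,,\qquad (10^M,\ Z\,10)\,,
\qquad\text{where } Z\in\{10^M,10^N\}^+ .
\end{equation}
The reduction starts directly from Turing machines, runs in polynomial time,
and uses no earlier result on small instances.

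There are two ideas in the proof. The first is geometric. An instance with
many pairs can be drawn as a periodic planar graph, in which a sequence of
pairs is a path, and a path can be approximated by a walk made of just two
kinds of small steps. The identity of a pair is then carried by the
\emph{position} of the walk and needs no letter of its own. The second idea
is arithmetic. A solution of~\eqref{eq-shape} describes such a walk, and it
also cuts a word made of many copies of $Z$ into pieces. We choose the
lengths so that the offset of a cut inside its copy of $Z$ determines, up to
the periods of the graph, two points of the walk. These are the points where
the two sides of the simulated instance produce the same position of their
common image. Thus $Z$ can serve as a table of the permitted offsets. The
simulation requires that the length difference between the two sides varies
slowly, and this can be arranged for instances that encode Turing machines.

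One ingredient is due to Neary~\cite{neary} and is also used in~\cite{HS}:
pairs that emit only $0$'s, the number of which is checked later against a
codeword. Our first two pairs are of this kind. In those works the count is
the fixed deletion number of a tag system, and two further pairs produce its
output. Here the count takes two values and is itself the output.

\paragraph{Applications to embedding and matrix problems.}
Our starting point was the work of Karandikar and Schnoebelen~\cite{KS} on
Post Embedding Problems~\cite{CS}, where $u(\sigma)$ need only be a scattered
subword of $v(\sigma)$. They obtain a computable bound on shortest solutions
for any number of pairs, even under regular constraints on the solution and
on the prefixes that must embed. They also show that decidability is lost
once the constraints can compare lengths, because $\PCP$ reappears. Our
result determines how little is needed for this: one length comparison and
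three pairs, with no regular constraint.

Bounds on the number of pairs also control many undecidability bounds for
matrix semigroups~\cite{paterson,CHHN}. We obtain undecidability of the
zero-in-the-corner problem for three $3\times3$ matrices, and of mortality
for four $3\times3$, three $5\times5$, or two $9\times9$ matrices.

\paragraph{Outline of the article.}
Section~\ref{sec-defn} fixes notation and describes the solutions
of~\eqref{eq-shape}. Section~\ref{sec-tm} encodes Turing machines in
instances of a normal form, and Section~\ref{sec-draw} draws these instances
in the plane. Section~\ref{sec-three} is the core of the article, the
simulation by three pairs. Section~\ref{sec-undec} derives the
undecidability results.

\section{Words and solutions}
\label{sec-defn}

\paragraph{Words.}
Words may be finite or infinite, and $|s|=\infty$ in the second case.
Positions are numbered from $0$. We write $s[m]$ for the letter at position
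$m$, and $s[0,j)$ for the prefix of length $j$. All our morphisms are
non-erasing. We often identify a letter $t\in\Sigma$ with the pair
$(u(t),v(t))$. Note that a finite solution $\sigma$ gives an infinite
solution $\sigma^\omega$.

\paragraph{Normal instances and drift.}
An instance is \emph{normal} if
\[
\bigl(|u(t)|,|v(t)|\bigr)\in\{(1,2),\,(2,1),\,(3,3)\}
\qquad\text{for all } t\in\Sigma .
\]
For a word $w=t_1t_2\cdots$ over $\Sigma$ we let
\[
U_j\egdef|u(t_1\cdots t_j)|\,,\qquad
V_j\egdef|v(t_1\cdots t_j)|\,,\qquad
h_j\egdef V_j-U_j\,.
\]
If $w$ is a solution, each position $m$ of $u(w)=v(w)$ determines two indices
$i,j$ by
\begin{equation}
\label{eq-overlap}
U_{i-1}\leq m<U_i\qquad\text{and}\qquad V_{j-1}\leq m<V_j\,.
\end{equation}
The \emph{drift} of $w$ is the supremum of $|h_i-h_j|$ over all positions
$m$. A bound on the drift puts no bound on the $h_j$'s themselves.

\paragraph{Self-cutting words.}
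Consider two letters $\ttx,\tty$ with \emph{weights} $\wt(\ttx)=1$ and
$\wt(\tty)=2$. The weight of a word is the sum of the weights of its
letters. A \emph{mark} of a word over $\{\ttx,\tty\}$ is the weight of a
prefix that is immediately followed by an $\ttx$.

Let $W\in\{\ttx,\tty\}^+$ have weight $L$, and let $J(\ttx)$ and $J(\tty)$ be
distinct positive integers. Define a morphism $\code{\cdot}$ by
$\code{\ttx}=10^{J(\ttx)}$ and $\code{\tty}=10^{J(\tty)}$. The instance
$I(W,J)$ has the three pairs
\[
\tta=\bigl(\code{\ttx},\,0\bigr)\,,\qquad
\ttb=\bigl(\code{\tty},\,00\bigr)\,,\qquad
\ttc=\bigl(\code{\ttx},\,\code{W}10\bigr)\,,
\]
so it is of the form~\eqref{eq-shape}. Put $\ell(\ttx)=L+1$ and
$\ell(\tty)=L+2$, and extend $\ell$ and $J$ additively to finite words. For a
word $s$ over $\{\ttx,\tty\}$ let
\[
E(s)\egdef W\,s[0]\;W\,s[1]\;W\,s[2]\cdots
\]
When $s$ is finite, $E(s)$ has weight $\ell(s)$.

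\begin{defn}
A non-empty word $s$ is \emph{balanced} if it is infinite, or if it is finite
and $J(s)=\ell(s)$. It is \emph{self-cutting} if it is balanced and
$J(s[0,j))$ is a mark of $E(s)$ for every $j<|s|$.
\end{defn}

Equivalently, $E(s)$ can be cut into consecutive factors that all begin with
$\ttx$ and have weights $J(s[0]),J(s[1]),\ldots$

\begin{lem}
\label{lem-selfcut}
$I(W,J)$ has a finite (resp., infinite) solution if, and only if, there is a
finite (resp., infinite) self-cutting word.
\end{lem}
\begin{proof}
Write $u',v'$ for the morphisms of $I(W,J)$, and define $\pi$ by
$\pi(\tta)=\pi(\ttc)=\ttx$ and $\pi(\ttb)=\tty$. Then
$u'(\sigma)=\code{\pi(\sigma)}$. This word begins with $1$, and has
infinitely many $1$'s when $\sigma$ is infinite. Hence a solution begins with
$\ttc$, and an infinite solution has infinitely many $\ttc$'s.

So consider $\sigma=\sigma_0\sigma_1\cdots$ with all
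$\sigma_j\in\ttc\{\tta,\ttb\}^*$. We have
$v'(\sigma_j)=\code{W}\,10^{\wt(\pi(\sigma_j))}$. Factoring $u'(\sigma)$ and
$v'(\sigma)$ into blocks from $10^*$, we see that they are equal exactly when
there is a word $s$ such that $\wt(\pi(\sigma_j))=J(s[j])$ for all $j$, and
$\pi(\sigma_0)\pi(\sigma_1)\cdots=E(s)$. The lemma follows since $\pi$ maps
$\ttc\{\tta,\ttb\}^*$ bijectively onto $\ttx\{\ttx,\tty\}^*$.
\end{proof}

\section{Turing machines and solutions of small drift}
\label{sec-tm}

Our Turing machines are deterministic and start on a blank tape that is
infinite to the right. They never move off its left end, and they halt
exactly when they reach the accepting state $\qacc$ or the rejecting state
$\qrej$. This section adapts the classical simulation of such a machine by a
queue.

\begin{thm}
\label{theo-normal}
From a Turing machine $\calM$ one can compute in polynomial time a normal
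instance $I$ such that:
\begin{description}
\item[(a)] if $I$ has a finite solution then $\calM$ accepts, and if $I$ has
an infinite solution then $\calM$ does not reject;
\item[(b)] if $\calM$ accepts (resp., runs forever) then $I$ has a finite
(resp., infinite) solution of drift at most $5$.
\end{description}
\end{thm}

Let $\Upsilon$ be the tape alphabet, $\square$ the blank, $q_0$ the initial
state and $\delta$ the transition function. Let $\#$ be a new letter. We use
the following rules, where $a,b\in\Upsilon$ and
$c,d\in\Upsilon\cup\{\#\}$:
\[
\begin{array}{lll}
\text{(R1)} & c\,q\,a\to c\,b\,q' & \text{if }\delta(q,a)=(q',b,\text{right}),\\
\text{(R2)} & c\,q\,a\to q'c\,b & \text{if }\delta(q,a)=(q',b,\text{left})\text{ and }c\neq\#,\\
\text{(R3)} & q\,\#\,\#\to q\,\square\,\# & \text{if }q\notin\{\qacc,\qrej\},\\
\text{(R4)} & \qacc\,c\,d\to\#\,\qacc\,d\,, &\\
\text{(R5)} & \qacc\,\#\,\#\to\#\,\#\,\#\,. &
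\end{array}
\]
We first build a normal instance $I_0$. Its words use $\Upsilon$, $\#$, five
\emph{start letters} $\$_0,\ldots,\$_4$, and \emph{state letters}
$q^{(\kappa)}$, where $q$ is a state and $\kappa\in\{0,\ldots,9\}$ is a
\emph{clock}. It has four kinds of pairs.
\begin{itemize}
\item The \emph{start pairs} are $(\$_0,\ \$_0\$_1)$, $(\$_1,\ \$_2\$_3)$,
$(\$_2,\ \$_4\,q_0^{(0)})$, $(\$_3,\ \square\#)$ and $(\$_4,\ \#\#)$.
\item The \emph{growing pair} is $(\#,\#\#)$ and the \emph{shrinking pair} is
$(\#\#,\#)$.
\item Each rule $\alpha\to\beta$ gives \emph{rule pairs} $(\alpha,\beta)$,
with any clock on the state in $\alpha$, and clock $0$ on the state in
$\beta$ if there is one.
\item The \emph{copy pairs} are the $(\alpha,\alpha')$ where $|\alpha|=3$,
$\alpha$ has no start letter and no clock $9$, and $\alpha'$ is $\alpha$ with
every clock incremented.
\end{itemize}
A solution of $I_0$ is \emph{proper} if it begins with $(\$_0,\$_0\$_1)$. If
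$v(t_1\cdots t_j)=u(t_1\cdots t_j)\,\gamma$, we call $\gamma$ the
\emph{queue} after $j$ pairs. A queue \emph{encodes a configuration} if,
ignoring the clock, it is a cyclic shift of a word $\alpha\,q\,\beta\,\#^m$
with $\alpha,\beta\in\Upsilon^*$, $|\alpha\beta|\geq1$ and $m\geq1$. The
configuration has state $q$, tape $\alpha\beta\square\square\cdots$, and its
head just after $\alpha$.

\begin{lem}
\label{lem-tm-sound}
If $I_0$ has a proper solution $w$ and $\calM$ does not accept, then $w$ is
infinite and $\calM$ runs forever.
\end{lem}
\begin{proof}
When the queue begins with a start letter, the next pair is forced. So $w$
begins with the five start pairs, and these leave the queue
$q_0^{(0)}\square\#\#\#$, which encodes the initial configuration.

A queue that encodes a configuration has length at least $3$. The next pair
$t$ therefore removes $u(t)$ from its front and appends $v(t)$, i.e., it
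rewrites a factor of the cyclic word. If the state is not $\qacc$, the new
queue encodes the successor configuration when $t$ comes from (R1) or (R2),
and the same configuration otherwise. Since $\calM$ does not accept, all
later queues encode configurations of its run. None is empty, so $w$ is
infinite.

Every letter in the queue is eventually removed. Hence the state letter is
removed infinitely often, and at most nine times in a row by copy pairs. So
infinitely many rules are applied. Between two uses of (R3) there is a use of
(R1) or (R2). Thus $\calM$ makes infinitely many steps.
\end{proof}

\begin{lem}
\label{lem-tm-complete}
If $\calM$ accepts (resp., runs forever) then $I_0$ has a finite (resp.,
infinite) proper solution $w$ of drift at most $5$, with $U_j<V_j$ whenever
$0<j<|w|$.
\end{lem}
\begin{proof}
For a queue of length $\lambda$, an \emph{idle round} is a sequence of
$\lambda$ copy pairs. It removes $3\lambda$ letters and restores the queue,
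except that the clock increases by $3$. If $\lambda$ is coprime with $3$, an
idle round passes through all cyclic shifts of the queue. We can then reach
any chosen shift by a \emph{rotation}, i.e., by an initial part of an idle
round.

We begin $w$ with the start pairs, so that $\lambda=5$ and the queue contains
$\#^3$. As long as the state is not $\qacc$, we repeat the following: an idle
round, a rotation that brings $\#^3$ to the front, three growing pairs,
another rotation, and the applicable rule among (R1)--(R3). This preserves
$\lambda\equiv2\pmod 3$ and the presence of at least three $\#$'s. The clock
is at most $9$ when the rule resets it.

If $\qacc$ is reached, we alternate rotations with (R4) until every other
letter is $\#$. We then rotate and apply (R5), which leaves the queue
$\#^\lambda$. Finally we alternate idle rounds with single shrinking pairs
until the queue is empty. As only $\#$ occurs in this phase, these pairs can
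be used even when the queue has length $1$ or $2$.

It remains to bound the drift. The pairs of $w$ with $|u(t)|\neq|v(t)|$ come
in \emph{bursts} of at most five consecutive pairs, and there is an idle
round between any two bursts. Let $m,i,j$ satisfy~\eqref{eq-overlap}. From
$V_{j-1}\leq m<U_i\leq V_i$ we get $j\leq i$. An idle round
$t_{a+1}\cdots t_b$ satisfies $V_a\leq U_b$. If it had $j\leq a$ and
$b\leq i-1$, we would get
\[
m<V_j\leq V_a\leq U_b\leq U_{i-1}\leq m\,.
\]
Therefore $t_{j+1}\cdots t_i$ meets at most one burst, and
$|h_i-h_j|\leq5$.
\end{proof}

To finish the proof of Theorem~\ref{theo-normal} we exclude improper
solutions, using a variant of the usual barring of letters. The pairs of $I$
are obtained from those of $I_0$ by attaching a bit to every occurrence of a
letter, in all possible ways, with one restriction. Except for
$(\$_0,\$_0\$_1)$, the first letters of $u(t)$ and of $v(t)$ must carry
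different bits. Erasing the bits in a solution of $I$ then yields a proper
solution of $I_0$, so (a) follows from Lemma~\ref{lem-tm-sound}.

For (b), take $w$ from Lemma~\ref{lem-tm-complete} and assign bits to the
positions of $u(w)=v(w)$ from left to right. For $0<j<|w|$, position $V_j$
gets the bit opposite to that of the earlier position $U_j$. All other
positions get $0$. This gives a solution of $I$ with the same drift.

\section{Drawing a normal instance in the plane}
\label{sec-draw}

In this section and the next we fix a normal instance $I=(u,v)$ with
$\Sigma=\{1,\ldots,r\}$, $r\geq1$, and a natural number $C$. We let
\[
n\egdef1000(r+C)+1\,,\qquad\eta\egdef1/n\,.
\]
Points of the plane have coordinates $(\tau,h)$. \emph{All distances} refer
to the norm $\|(\tau,h)\|\egdef2|\tau|+|h|$. We use the linear forms
\[
U\egdef\frac{3\tau-h}{2}\,,\qquad V\egdef\frac{3\tau+h}{2}\,.
\]
They satisfy $V-U=h$ and $|U(p)|,|V(p)|\leq\|p\|$.

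\paragraph{Nodes and arcs.}
A \emph{node} is a point of $\Int^2$ with $\tau\equiv h\pmod2$. The nodes
form a lattice on which $U$ and $V$ are integers, and distinct nodes are at
distance at least $2$. For $t\in\Sigma$, let $e_t$ be the node with
$U(e_t)=|u(t)|$ and $V(e_t)=|v(t)|$. Since $I$ is normal, $e_t$ is one of
$(1,1)$, $(1,-1)$ and $(2,0)$.

For a node $z$, the \emph{arc} $A(z,t)$ is the polygonal line through the
three points
\[
z\,,\qquad z+\frac{e_t}{2}+\Bigl(0,\frac{t\,\tau(e_t)}{20r}\Bigr)\,,\qquad z+e_t\,;
\]
see Fig.~\ref{fig-arcs}. Its slopes $dh/d\tau$ lie in $[-1.1,1.1]$. In
particular $U$ and $V$ increase along arcs, at a rate of at least $0.95$ per
unit of $\tau$.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=2.8cm,y=1.3cm]
\foreach \b in {0.06,0.17}{
 \draw (0,0)--(0.5,0.5+\b)--(1,1)--(1.5,0.5+\b)--(2,0);
 \draw (0,0)--(0.5,-0.5+\b)--(1,-1)--(1.5,-0.5+\b)--(2,0);
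 \draw (0,0)--(1,2*\b)--(2,0);}
\fill (0,0) circle (2pt) node[left] {$(0,0)$};
\fill (1,1) circle (2pt) node[above] {$(1,1)$};
\fill (1,-1) circle (2pt) node[below] {$(1,-1)$};
\fill (2,0) circle (2pt) node[right] {$(2,0)$};
\end{tikzpicture}
\caption{Arcs between four nodes, with two pairs of each type (not to scale)}
\label{fig-arcs}
\end{figure}

\begin{lem}[Separation]
\label{lem-sep}
Let $A$ be an arc.
\begin{description}
\item[(a)] A node that is not an end of $A$ is at distance at least $0.9$
from $A$.
\item[(b)] Let $p\in A$ be at distance at least $1/5$ from both ends of $A$.
Then $\tau(p)$ differs by at least $1/16$ from the $\tau$-coordinates of these
ends, and $p$ is at distance more than $5\eta$ from every other arc.
\end{description}
\end{lem}
\begin{proof}
All slopes are less than $2$ in absolute value. So the point of an arc, or of
the chord joining its ends, that is closest to a given point is the one with
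the closest $\tau$-coordinate.

For (a), a node that is not an end of $A$ is at distance at least $1$ from
the chord, and every point of $A$ is within $0.1$ of the chord.

For (b), let $d$ be the smaller of the two differences of
$\tau$-coordinates. Then $3.1\,d\geq1/5$, so $d\geq1/16$. Let $A'$ be
another arc. If $\tau(p)$ is outside the $\tau$-range of $A'$, the point of
$A'$ closest to $p$ is a node, and its distance to $p$ is at least $1/5$ by
(a) or by assumption.

Otherwise $p$ lies in a strip $j\leq\tau\leq j+1$, with $j\in\Int$, that both
arcs cross. Put $\theta=\tau(p)-j$ and $\mu=\min(\theta,1-\theta)$. At
$\tau(p)$, the heights of the arcs crossing this strip fall into the families
\[
a+\beta\theta\,,\qquad a+\theta+\beta\mu\,,\qquad
a+1+\beta(1-\theta)\,,\qquad a+2-\theta+\beta\mu\,,
\]
where $a\equiv j\pmod2$, and where $\beta=t/(10r)\leq0.1$ for an arc of the
pair $t$. The families are listed from bottom to top, and are followed by
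those for $a+2$. The gaps above them are at least $0.9\,\theta$,
$0.9(1-\theta)$, $0.9(1-\theta)$ and $0.9\,\theta$, respectively. According
to the family of $A$, we have $d=\theta$, $\mu$, $1-\theta$ or $\mu$. So arcs
in other families are at distance at least $0.9\,d$ from $p$, and other arcs
in the same family at distance at least $d/(10r)$. Finally,
$1/(160r)>5\eta$.
\end{proof}

\paragraph{Junctions, lanes and labels.}
The \emph{junction} of a node is the open ball of radius $1/4$ around it. The
\emph{lane} of an arc $A$ is the set of points that are within $2\eta$ of $A$
and lie in no junction. Junctions and lanes are called \emph{regions}.

A point in the lane of $A$ is within $2\eta$ of a point of $A$ to which
Lemma~\ref{lem-sep}.b applies. Hence points in different lanes are more than
$\eta$ apart. Together with Lemma~\ref{lem-sep}.a, this shows:
\begin{quote}
$(\ast)$\quad The regions are pairwise disjoint. If two points in different
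regions are within $\eta$ of each other, then these regions are the lane of
an arc and the junction of one of its ends.
\end{quote}

A real number is \emph{central} if its fractional part is in $[1/4,3/4]$. If
$U(p)$ or $V(p)$ is central, then $p$ lies in no junction. Suppose that
$U(p)$ is central and that $p$ is within $2\eta$ of an arc $A(z,t)$. This arc
is unique by $(\ast)$, and $U(z)<U(p)<U(z+e_t)$. We may thus define
\[
\lab_u(p)\egdef u(t)\bigl[\lfloor U(p)\rfloor-U(z)\bigr]\,.
\]
For all other points $\lab_u(p)$ is undefined. The label $\lab_v(p)$ is
defined in the same way from $V$ and $v$. The set of arcs and both labelings
are invariant under translation by nodes.

The \emph{curve} of a non-empty word $w=t_1t_2\cdots$ is the union of the
arcs $A(z_{j-1},t_j)$, where $z_j\egdef e_{t_1}+\cdots+e_{t_j}$. We have
$U(z_j)=U_j$, $V(z_j)=V_j$ and $h(z_j)=h_j$. Consequently, for any $p$ within
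$2\eta$ of this curve,
\begin{equation}
\label{eq-labels}
\begin{aligned}
\lab_u(p)&=u(w)\bigl[\lfloor U(p)\rfloor\bigr]&&\text{if $U(p)$ is central,}\\
\lab_v(p)&=v(w)\bigl[\lfloor V(p)\rfloor\bigr]&&\text{if $V(p)$ is central.}
\end{aligned}
\end{equation}

\paragraph{Walks.}
Let $\Delta\egdef n(20n+3)$. We define two vectors $\vx$ and $\vy$, the
\emph{steps}, by the first two columns of the following table:
\[
\begin{array}{c|cccc}
 & \Delta\cdot\tau & \Delta\cdot h & \Delta\cdot U & \Delta\cdot V\\\hline
\vx & 2n & -4n & 5n & n\\
\vy & 6n+1 & 8n+1 & 5n+1 & 13n+2
\end{array}
\]
Direct computation gives
\begin{gather}
\label{eq-norms}
\|\vx\|\leq\|\vy\|=\|\vx+\vy\|=\|\vy-\vx\|=\|2\vx-\vy\|=\eta\,,
\\
\label{eq-lattice}
(1,1)=n\,\vx+3n\,\vy\,,\qquad(2,0)=(8n+1)\,\vx+4n\,\vy\,.
\end{gather}
Let $F\egdef\Int\vx+\Int\vy$. On $F$, the forms $\Delta h$, $\Delta U$ and
$\Delta V$ take integer values.

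\begin{lem}
\label{lem-nodes}
The nodes are exactly the points $p\in F$ with $h(p)\in\Int$.
\end{lem}
\begin{proof}
All nodes are in $F$ by~\eqref{eq-lattice}. Conversely, let $p\in F$ have
$h(p)\in\Int$, and write $p-h(p)(1,1)=a\vx+b\vy$ with $a,b\in\Int$. Applying
$h$ gives $4na=(8n+1)b$. Since $4n$ and $8n+1$ are coprime, $a\vx+b\vy$ is an
integer multiple of $(2,0)$.
\end{proof}

The \emph{walk} of a word $s$ over $\{\ttx,\tty\}$ is the sequence
$p_0,p_1,\ldots$ in $F$ where $p_0=0$, and where $p_{j+1}-p_j$ is $\vx$ or
$\vy$ according as $s[j]$ is $\ttx$ or $\tty$.

\begin{lem}[From curves to walks]
\label{lem-approx}
For every non-empty $w$ there is a non-empty $s$, finite exactly when $w$ is,
whose walk stays within $\eta$ of the curve of $w$ and visits every $z_j$. In
the finite case the walk ends at $z_{|w|}$.
\end{lem}
\begin{proof}
The slope of $\vx$ is $-2$ and the slope of $\vy$ exceeds $1.1$. So, when a
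point $\alpha\vx+\beta\vy$ moves along the curve, both $\alpha$ and $\beta$
increase strictly. Write $\ttx$ whenever $\alpha$ reaches a positive integer
and $\tty$ whenever $\beta$ does, with $\ttx$ first in case of a tie. The
resulting walk visits every point of $F$ on the curve. Each of its points
differs from a point of the curve by a vector in $[0,1]\vx+[0,1]\vy$, whose
norm is at most $\eta$ by~\eqref{eq-norms} and convexity.
\end{proof}

\begin{lem}[From walks to curves]
\label{lem-track}
Let $s$ be non-empty. Assume that each point of its walk is within $\eta$ of
some arc, and that the walk ends at a node if $s$ is finite. Then there is a
non-empty $w$, finite exactly when $s$ is, such that each point of the walk
that lies in no junction is within $\eta$ of the curve of $w$. In the finite
case the curve and the walk end at the same node.
\end{lem}
\begin{proof}
By $(\ast)$, each point of the walk lies in exactly one region, and if this
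region is the lane of $A$ then the point is within $\eta$ of $A$. Moreover,
the walk can only change regions between a lane and the junction of one of
its ends.

Let $A$ lead from $z$ to $z'$ and let $p$ be in its lane. By
Lemma~\ref{lem-sep}.b we have $\tau(z)<\tau(p)<\tau(z')$. Each step
$\mathbf{d}\in\{\vx,\vy\}$ satisfies $|h(\mathbf{d})|\leq2\tau(\mathbf{d})$,
and therefore
\[
\|p+\mathbf{d}-z\|\geq\|p-z\|\geq1/4
\qquad\text{and}\qquad
\|p-\mathbf{d}-z'\|\geq\|p-z'\|\geq1/4\,.
\]
So the walk can enter this lane only from the junction of $z$, and can leave
it only for the junction of $z'$.

The regions visited are thus the junction of $z_0=0$, the lane of some
$A(z_0,t_1)$, the junction of $z_1$, the lane of some $A(z_1,t_2)$, and so
on. Let $w=t_1t_2\cdots$. An infinite walk leaves every bounded set, so it
gives an infinite $w$. A finite walk ends at a node other than $0$, and this
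node must be $z_{|w|}$.
\end{proof}

\section{Simulating a normal instance with three pairs}
\label{sec-three}

This section establishes the following simulation.

\begin{thm}
\label{theo-three}
From a normal instance $I$ and a number $C$ in unary, one can compute in
polynomial time an instance $I(W,J)$ such that:
\begin{description}
\item[(a)] if $I(W,J)$ has a finite (resp., infinite) solution, then so has
$I$;
\item[(b)] if $I$ has a finite (resp., infinite) solution of drift at most
$C$, then $I(W,J)$ has a finite (resp., infinite) solution.
\end{description}
\end{thm}

We would like $\ell$ and $J$ to be the same multiple of $U$ and $V$, so that
cuts occur where the two sides of $I$ are aligned. However, $\ell(\ttx)$ and
$\ell(\tty)$ must differ by exactly $1$, while being large enough for $W$ to
hold our table. We achieve this with a correction proportional to $h$. The
bound on the drift will keep its effect small.

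\paragraph{The lengths.}
Let $K\egdef2\Delta$ and $D\egdef1+(12n+1)K$. Define the linear forms
\[
\ell\egdef\Delta\,(D\,U-K\,h)\,,\qquad J\egdef\Delta\,(D\,V-K\,h)\,.
\]
Their values on the steps are
\begin{align*}
\ell(\vx)&=5n+(60n^2+9n)K\,, & \ell(\vy)&=\ell(\vx)+1\,,\\
J(\vx)&=n+(12n^2+5n)K\,, & J(\vy)&=13n+2+(156n^2+29n+1)K\,,
\end{align*}
and in particular
\begin{equation}
\label{eq-jumps}
0<J(\vx)<J(\vy)\leq3\,\ell(\vx)\,.
\end{equation}
We take $J(\ttx)\egdef J(\vx)$, $J(\tty)\egdef J(\vy)$ and
$L\egdef\ell(\vx)-1$. Note that $L$ is even, because $n$ is odd and $K$ is
even. This agrees with the notation of Section~\ref{sec-defn}: on the walk of
$s$ we have $\ell(p_j)=\ell(s[0,j))$ and $J(p_j)=J(s[0,j))$. Since
$J-\ell=D\Delta h$, a finite non-empty $s$ is balanced exactly when its walk
ends at height $h=0$.

For $p,q\in F$, the \emph{gap} is $g(p,q)\egdef V(p)-U(q)$ and the
\emph{offset} is
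\begin{equation}
\label{eq-offset}
\Phi(p,q)\egdef J(p)-\ell(q)
=D\cdot\Delta\,g(p,q)-K\cdot\Delta\bigl(h(p)-h(q)\bigr)\,.
\end{equation}

\begin{lem}[Decoding]
\label{lem-decode}
Let $p,q\in F$ satisfy $\Phi(p,q)=0$ and $|g(p,q)|<2$. Then $g(p,q)=0$, and
$p$ and $q$ are nodes.
\end{lem}
\begin{proof}
As $D$ and $K$ are coprime, \eqref{eq-offset} shows that $K$ divides the
integer $\Delta\,g(p,q)$, whose absolute value is less than $K$. Hence
$g(p,q)=0$, and then $h(p)=h(q)$. By Lemma~\ref{lem-nodes}, $q-p$ is a node.
Therefore
\[
h(q)=h(p)=V(p)-U(p)=U(q-p)
\]
is an integer, and Lemma~\ref{lem-nodes} applies to $p$ and to $q$.
\end{proof}

\paragraph{The word $W$.}
We say that $(p,q)\in F^2$ is \emph{good} if
\begin{description}
\item[(G1)] $p$ is within $\eta$ of some arc,
\item[(G2)] $|g(p,q)|\leq1/10$, and
\item[(G3)] $\lab_v(p)=\lab_u(q)$ in case both are defined.
\end{description}
Let
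\[
P\egdef\{\Phi(p,q)\mid(p,q)\text{ is good}\}\cap\{0,\ldots,L-1\}\,.
\]
Since $(0,0)$ is good, $0\in P$. We define $W\egdef W_0W_1\cdots W_{L/2-1}$,
where $W_i=\ttx\ttx$ if $P$ meets $\{2i,2i+1\}$, and $W_i=\tty$ otherwise.
Then $W$ has weight $L$. Every element of $P$ is a mark of $W$, and every
mark of $W$ is within $1$ of an element of $P$.

\begin{lem}
\label{lem-table}
The set $P$ is computable in polynomial time. If $p,q\in F$ satisfy
$\Phi(p,q)\in P$ and $|g(p,q)|\leq1$, then $(p,q)$ is good.
\end{lem}
\begin{proof}
Translating $(p,q)$ by $\bigl((2,0),(2,0)\bigr)$ or by
$\bigl((1,3),(3,3)\bigr)$ changes neither the gap, nor the offset, nor
goodness. So, to compute $P$, we may assume $p\in[0,2)\times[0,3)$. Then (G2)
bounds $|U(q)|$ by a constant. By~\eqref{eq-offset}, the condition
$0\leq\Phi(p,q)<L$ gives $|h(p)-h(q)|\leq(D\Delta/10+L)/(K\Delta)=O(n)$. As
$F\subseteq\frac1\Delta\Int^2$, there are polynomially many candidates
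$(p,q)$. Each is tested against the $O(r)$ nearby arcs in rational
arithmetic.

For the second claim, let $(p',q')$ be good with $\Phi(p',q')=\Phi(p,q)$. By
linearity, Lemma~\ref{lem-decode} applies to $(p-p',q-q')$. Thus
$g(p,q)=g(p',q')$, and $p-p'$ and $q-q'$ are nodes. Conditions (G1)--(G3)
therefore carry over to $(p,q)$.
\end{proof}

The numbers $L$, $J(\ttx)$ and $J(\tty)$ are $O(n^4)$, so $I(W,J)$ is
computable in polynomial time.

\paragraph{Locating the cuts.}
Let $s$ be a balanced word with walk $p_0,p_1,\ldots$ For each $j<|s|$ there
is a unique index $i(j)<|s|$ with
$\ell(p_{i(j)})\leq J(p_j)<\ell(p_{i(j)+1})$. We write
\[
q_j\egdef p_{i(j)}\,,\qquad
\varphi_j\egdef\Phi(p_j,q_j)\,,\qquad
g_j\egdef g(p_j,q_j)\,.
\]
Thus $0\leq\varphi_j\leq L+1$, and \emph{$s$ is self-cutting if, and only if,
$\varphi_j$ is a mark of $W\,s[i(j)]$ for every $j<|s|$}.

By~\eqref{eq-jumps} we have $0\leq i(j+1)-i(j)\leq3$. Each step increases $U$
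and $V$ by an amount in $(0,\eta]$. Hence
\begin{equation}
\label{eq-slow}
g_0=0\qquad\text{and}\qquad|g_{j+1}-g_j|\leq3\eta\quad\text{for }j+1<|s|\,.
\end{equation}

\begin{lem}[Soundness]
\label{lem-sound}
If there is a finite (resp., infinite) self-cutting word $s$, then $I$ has a
finite (resp., infinite) solution.
\end{lem}
\begin{proof}
We first find, for each $j<|s|$, a point $q'_j\in F$ with
\[
\|q'_j-q_j\|\leq\eta\qquad\text{and}\qquad\Phi(p_j,q'_j)\in P\,.
\]
If $\varphi_j$ is a mark of $W$, then $\varphi_j-\theta\in P$ for some
$\theta\in\{-1,0,1\}$, and we take $q'_j=q_j+\theta(\vy-\vx)$. Otherwise
$\varphi_j=L=\ell(2\vx-\vy)$, and we take $q'_j=q_j+2\vx-\vy$, which gives
the offset $0$. In both cases the bound on the distance comes
from~\eqref{eq-norms}.

Next we show by induction on $j$ that $(p_j,q'_j)$ is good and that
$|g_j|\leq1/10+\eta$. From~\eqref{eq-slow} and the induction hypothesis we
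get $|g(p_j,q'_j)|\leq1/10+5\eta\leq1$. So $(p_j,q'_j)$ is good by
Lemma~\ref{lem-table}, and (G2) restores the bound on $|g_j|$.

By (G1), every $p_j$ with $j<|s|$ is within $\eta$ of an arc. If $s$ is
finite, its walk ends at height $0$, hence at a node by
Lemma~\ref{lem-nodes}. Let $w$ be the word given by Lemma~\ref{lem-track}. In
the finite case its curve ends at height $0$, so $|u(w)|=|v(w)|$. In the
infinite case both lengths are $\infty$.

Consider a position $m<|v(w)|$. Along the walk, $V$ increases from $0$ to
$|v(w)|$ in increments of at most $\eta$. So $V(p_j)$ is within $\eta$ of
$m+1/2$ for some $j<|s|$. Then $U(q'_j)$ and $U(q_j)$ are within $1/10+2\eta$
of $m+1/2$. These three numbers are central and have integer part $m$. In
particular the points $p_j$ and $q_j$ of the walk lie in no junction, so they
are within $\eta$ of the curve of $w$, and $q'_j$ is within $2\eta$ of it.
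Now~\eqref{eq-labels} and (G3) give
\[
v(w)[m]=\lab_v(p_j)=\lab_u(q'_j)=u(w)[m]\,.
\]
Thus $w$ is a solution.
\end{proof}

The converse uses the drift through the following estimate.

\begin{lem}
\label{lem-drift}
Let $w$ be a solution of $I$ of drift at most $C$. If $p,q\in F$ are within
$\eta$ of its curve and $|g(p,q)|\leq1/2$, then $|h(p)-h(q)|\leq C+3$.
\end{lem}
\begin{proof}
Choose points $\bar p$ and $\bar q$ on the curve within $\eta$ of $p$ and
$q$. Since $|u(w)|=|v(w)|$, there is a point $\hat q$ on the curve with
$U(\hat q)=V(\bar p)$. We have $|U(\hat q)-U(\bar q)|\leq1/2+2\eta$, so the
bounds on the slopes give
\[
|h(\hat q)-h(\bar q)|\leq\frac{1.1}{0.95}\Bigl(\frac12+2\eta\Bigr)<0.6\,.
\]
Choose a position $m<|v(w)|$ with $m\leq V(\bar p)\leq m+1$, and let $i,j$ be
as in~\eqref{eq-overlap}. Then $\bar p$ is on the $j$th arc of the curve and
$\hat q$ is on the $i$th. On any arc, $h$ stays within $1$ of its final
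value. Hence $|h(\bar p)-h(\hat q)|\leq|h_j-h_i|+2\leq C+2$. Altogether,
$|h(p)-h(q)|\leq C+2.6+2\eta\leq C+3$.
\end{proof}

\begin{lem}[Completeness]
\label{lem-complete}
If $I$ has a finite (resp., infinite) solution $w$ of drift at most $C$, then
there is a finite (resp., infinite) self-cutting word.
\end{lem}
\begin{proof}
Let $s$ be given by Lemma~\ref{lem-approx}. It is balanced, since in the
finite case its walk ends at height $h_{|w|}=0$. We show that
$\varphi_j\in P$ for all $j<|s|$, which makes $s$ self-cutting.

First, $(p_j,q_j)$ is good. Condition (G1) holds by the choice of $s$. We
prove (G2) by induction on $j$. From~\eqref{eq-slow} and the induction
hypothesis we get $|g_j|\leq1/10+3\eta\leq1/2$, so Lemma~\ref{lem-drift}
applies. Also $0\leq\varphi_j<\ell(\vy)\leq D\Delta\,U(\vy)\leq
D\Delta\,\eta$ and $K/D\leq\eta$. Now~\eqref{eq-offset} yields
\[
|g_j|\leq\frac{\varphi_j}{D\Delta}+\frac{K}{D}\,|h(p_j)-h(q_j)|
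\leq(C+4)\,\eta\leq1/10\,.
\]
For (G3), suppose that both labels are defined. Then $V(p_j)$ and $U(q_j)$
are central and differ by at most $1/10$, so they have the same integer part
$m$. By~\eqref{eq-labels} the labels are $v(w)[m]$ and $u(w)[m]$, and these
letters are equal.

It remains to see that $\varphi_j<L$. Otherwise $\varphi_j$ is
$L=\ell(2\vx-\vy)$ or $L+1=\ell(\vx)$. Accordingly, let $q$ be
$q_j+2\vx-\vy$ or $q_j+\vx$, so that $\Phi(p_j,q)=0$ and
$\|q-q_j\|\leq\eta$. By Lemma~\ref{lem-decode}, $q$ is a node. It is within
$2\eta$ of the curve of $w$, so by Lemma~\ref{lem-sep}.a it is an end of one
of the arcs of this curve. The walk visits all these nodes, hence $q=p_i$ for
some $i$. But then $\ell(p_i)=J(p_j)$, which means $i=i(j)$ and
$\varphi_j=0$, a contradiction.
\end{proof}

By Lemma~\ref{lem-selfcut}, parts (a) and (b) of Theorem~\ref{theo-three} are
Lemmas~\ref{lem-sound} and~\ref{lem-complete}. This completes its proof.

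\section{Undecidability for $\PCP(3)$ and related problems}
\label{sec-undec}

\begin{thm}[Undecidability]
\label{theo-main}
From a Turing machine $\calM$ one can compute in polynomial time an instance
of the form~\eqref{eq-shape} that has a finite solution exactly when $\calM$
accepts, and an infinite solution exactly when $\calM$ does not reject.

Hence $\PCP(3)$ is $\Sigma^0_1$-complete and $\oPCP(3)$ is
$\Pi^0_1$-complete, even for non-empty words over a binary alphabet.
\end{thm}
\begin{proof}
Apply Theorem~\ref{theo-normal}, and then Theorem~\ref{theo-three} with
$C=5$. By the two parts (a), a finite solution implies that $\calM$ accepts,
and an infinite solution implies that $\calM$ does not reject. By the two
parts (b), there is an infinite solution if $\calM$ runs forever, and a
finite solution, hence also an infinite one, if $\calM$ accepts.

Membership of $\PCP(3)$ in $\Sigma^0_1$ is immediate. By K\H{o}nig's Lemma,
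an infinite solution exists exactly when there are words $\sigma$ of every
length such that one of $u(\sigma)$, $v(\sigma)$ is a prefix of the other.
This is a $\Pi^0_1$ condition.
\end{proof}

With the decidability of $\PCP(2)$~\cite{EKR} and of $\oPCP(2)$~\cite{HHK},
we obtain the complete classification.

\begin{cor}
\label{coro-class}
Each of $\PCP(k)$ and $\oPCP(k)$ is decidable if, and only if, $k\leq2$.
\end{cor}

\paragraph{Embedding with a length comparison.}
Write $\sqsubseteq$ for the scattered subword relation. Whether some
$\sigma\in\Sigma^+$ satisfies $u(\sigma)\sqsubseteq v(\sigma)$ can be decided
in logarithmic space~\cite{CS}. Adding the requirement
$|v(\sigma)|\leq|u(\sigma)|$ turns embedding into equality, so by
Corollary~\ref{coro-class} the resulting problem is undecidable exactly from
$|\Sigma|=3$ on. The reduction in~\cite{KS} from $\PCP$ to embedding problems
with Presburger or deterministic context-free constraints on suffixes adds
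two letters. Those problems are therefore undecidable for five letters and a
fixed regular constraint.

\paragraph{Products of integer matrices.}
A finite set of square matrices is \emph{mortal} if some product of its
members is the zero matrix. \emph{Scalar reachability} asks, given in
addition a row $\rho$ and a column $\xi$, whether $\rho\,\Pi\,\xi=0$ for some
possibly empty product $\Pi$ of members. The reductions below are known
(see~\cite{paterson,HH,CHHN}), and we recall them to make the counts
explicit.

\begin{cor}
The following problems on integer matrices are undecidable:
\begin{description}
\item[(a)] whether some non-empty product of three given $3\times3$ matrices
has $0$ in its upper right corner;
\item[(b)] scalar reachability for three $3\times3$ matrices, and for two
$5\times5$ matrices;
\item[(c)] mortality for four $3\times3$ matrices, for three $5\times5$
matrices, and for two $9\times9$ matrices.
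\end{description}
\end{cor}
\begin{proof}
For $\alpha\in\{0,1\}^*$, let $\val(\alpha)$ be the number that $\alpha$
denotes in base $3$ once its letters $0,1$ are replaced by the digits $1,2$.
This map is injective. Given an instance on $\{\tta,\ttb,\ttc\}$, and writing
$\alpha=u(\sigma)$ and $\beta=v(\sigma)$, let
\[
\Psi(\sigma)\egdef
\begin{pmatrix}
1&\val(\beta)&\val(\alpha)-\val(\beta)\\
0&3^{|\beta|}&3^{|\alpha|}-3^{|\beta|}\\
0&0&3^{|\alpha|}
\end{pmatrix}.
\]
Then $\Psi(\sigma\sigma')=\Psi(\sigma)\Psi(\sigma')$, and (a) follows from
Theorem~\ref{theo-main}.

For (b), let $\rho=(1,0,0)$ and let $\xi$ be the last column of $\Psi(t)$.
Scalar reachability then says that there is a solution ending with the pair
$t$, so it is undecidable for three $3\times3$ matrices. Next, write
$\Psi(t)=\bigl(\begin{smallmatrix}1&R_t\\0&B_t\end{smallmatrix}\bigr)$ with
$B_t$ of size $2\times2$, and let
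\[
X=\begin{pmatrix}1&R_\tta&R_\ttb\\0&B_\tta&B_\ttb\\0&0&0\end{pmatrix},
\qquad
Y=\begin{pmatrix}1&0&R_\ttc\\0&0&B_\ttc\\0&\mathrm{Id}&0\end{pmatrix}.
\]
On columns whose last two entries are zero, $X$, $XY$ and $YY$ act as
$\Psi(\tta)$, $\Psi(\ttb)$ and $\Psi(\ttc)$, and $Y$ leaves the first entry
unchanged. Every product of $X$ and $Y$ is a product of $X$, $XY$ and $YY$,
possibly preceded by one $Y$. So the same first entries are reachable from
$\xi$, padded with zeros, as before.

For (c), add the matrix $\xi\rho$ to an instance of (b). If
$\rho\,\Pi\,\xi=0$ then $\xi\rho\,\Pi\,\xi\rho=0$. Conversely, multiplying a
zero product by $\rho$ on the left and by $\xi$ on the right gives a
vanishing product of scalars $\rho\,\Pi_i\,\xi$. This proves the first two
claims. Finally, from $3\times3$ matrices $A_1,\ldots,A_4$ build
\[
X=\begin{pmatrix}A_1&A_2&A_3\\0&0&0\\0&0&0\end{pmatrix},
\qquad
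Y=\begin{pmatrix}0&0&A_4\\\mathrm{Id}&0&0\\0&\mathrm{Id}&0\end{pmatrix}.
\]
Let $S$ be the space of columns supported on the first block. On $S$, the
matrices $X$, $XY$, $XY^2$ and $Y^3$ act as $A_1,\ldots,A_4$, while $Y$ and
$Y^2$ are injective. Every product of $X$ and $Y$ is a product of those four
matrices, possibly preceded by $Y$ or $Y^2$. So if $\{X,Y\}$ is mortal then
so is $\{A_1,\ldots,A_4\}$. Conversely, a zero product of the $A_i$'s gives a
product $\Pi$ of $X$ and $Y$ that vanishes on $S$, and then $\Pi X=0$.
\end{proof}

\section{Concluding remarks}
\label{sec-concl}

Three pairs of words suffice for the undecidability of Post's Correspondence
Problem, with finite or with infinite solutions, and this number is optimal
in both cases. Two of the three pairs are determined by a single integer
each. The program of the simulated machine is stored in one word of the
remaining pair.

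Our instances have $u(\tta)=u(\ttc)$ and $v(\ttb)=v(\tta\tta)$, so neither
morphism is injective, and the construction depends on this. It says nothing
about $\PCP(3)$ for injective morphisms. Nor does it decide whether mortality
is already undecidable for three $3\times3$ matrices.

\end{document}
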